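\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\bF{{\mathbb F}}
\def\cF{{\mathscr F}}
\def\cO{{\mathscr O}}
\def\fm{{\mathfrak m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dlog}{dlog}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Entire leaves of foliations in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

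\begin{abstract}
We study entire curves tangent to a foliation by curves, in any dimension and with arbitrary singularities. On one birational model, every Zariski dense leaf meets every subvariety of codimension two with negligible reduced counting function. For leaves distributed according to a translation invariant measure, we deduce the sharp Second Main Theorem with truncation at level one and the degeneracy statement predicted for Campana's orbifolds.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let $X$ be a complex projective manifold and $\Delta=\sum_i(1-\frac1{m_i})D_i$ an orbifold divisor in the sense of Campana \cite{C04}, with simple normal crossing support. An entire curve not contained in this support is an orbifold curve if it meets each $D_i$ with multiplicity at least $m_i$. Such curves should be algebraically degenerate when $K_X+\Delta$ is big \cite[Conjecture 1.2]{Rou}. This would follow from the conjecture of Griffiths and Vojta.

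\begin{conjecture}\label{conj}
Let $D\subset X$ be a simple normal crossing divisor and $f:\bC\to X$ a Zariski dense entire curve. Then, outside a set of radii of finite measure,
$$T_f(r,K_X+D)\leq N^1_f(r,D)+o(T_f(r)).$$
\end{conjecture}

Here $T_f(r)$ is the order function for an ample line bundle, and $N^1$ counts points without multiplicity.

On surfaces the problem has been attacked through foliations. Jet differentials force the curve to lift to a leaf of a foliation by curves, and the inequality is then proved for leaves. Rousseau \cite{Rou} used McQuillan's theory \cite{McQ}, \cite{Br} for this second step. Recently Guo, Hou and Xie \cite{GHX1}, \cite{GHX2} proved conjecture \ref{conj} for all surfaces. Their foliations live on jet spaces of any dimension, but the argument needs expansion in every transverse direction, which they derive from the assumption $\dim X=2$. For leaves in higher dimension, Gasbarri, Pacienza and Rousseau \cite{GPR} and Deng \cite{Deng} obtained degeneracy statements under hypotheses on the singularities. Here we make no hypothesis on the dimension or on the singularities.

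In section 2, we describe the divisors transverse to a foliation by means of Puiseux series.

In section 3, we prove a finiteness theorem. A divisor over $Z$ is called \textit{dicritical} if it is not invariant by the foliation and its center on $Z$ has codimension at least two.

\begin{theorem}\label{finite}
A foliation by curves on a projective manifold has only finitely many dicritical divisors. Consequently it has none on a suitable smooth projective birational model.
\end{theorem}

In dimension two this is a consequence of Seidenberg's theorem \cite{Sei}. In general one may also approach it by reduction of singularities, for which see \cite{MP} in dimension three and the recent results used in \cite{GHX1}. Our proof uses no such reduction. The model plays the role of Okamoto's space of initial conditions \cite{Ok}.

In section 4, we deduce a result valid for all Zariski dense entire leaves.

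\begin{theorem}\label{codim}
Let $\cF$ be a foliation by curves without dicritical divisors on a projective manifold $Z$, and $f:\bC\to Z$ a Zariski dense entire curve tangent to $\cF$. Let $Y\subsetneq Z$ be an algebraic subset whose components of codimension one, if any, are invariant. Then
$$N^1_f(r,Y)=o(T_f(r))\qquad(r\to\infty).$$
\end{theorem}

This is an analogue, for reduced counting functions and arbitrary foliations, of the codimension two estimates of Yamanoi \cite{Ya} and Noguchi, Winkelmann and Yamanoi \cite{NWY} on semi-abelian varieties. It applies in particular to the singular set of $\cF$.

In section 5, we prove the sharp inequality for stationary leaves. A \textit{stationary curve} in $Z$ is a probability measure $\mu$ on the space of holomorphic maps $\bC\to Z$ which is invariant and ergodic under translations, and has finite mean area $\int\|f'(0)\|^2d\mu(f)$.

\begin{theorem}\label{smt}
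Let $\cF$ be a foliation by curves on a projective manifold $Z$, and $\mu$ a stationary curve in $Z$ which is almost surely Zariski dense and tangent to $\cF$. Let $\pi:Z\dashrightarrow X$ be a dominant rational map to a projective manifold of positive dimension, and $D\subset X$ a simple normal crossing divisor. Then for almost every $f$, the curve $g=\pi\circ f$ satisfies
$$T_g(r,K_X+D)\leq N^1_g(r,D)+o(T_g(r))\qquad(r\to\infty).$$
Moreover $X$ is special.
\end{theorem}

In section 6, we apply this to orbifold curves which solve algebraic differential equations.

We do not prove conjecture \ref{conj}, or the orbifold degeneracy conjecture, for all entire curves in dimension at least three. Theorems \ref{finite} and \ref{codim} require no stationarity, but our proof of theorem \ref{smt} uses it in an essential way.

\section{Foliations and Puiseux series}
\subsection{Branches}
Let $k$ be an algebraically closed field of characteristic zero and $K$ a finitely generated extension of transcendence degree $n$. We fix $x\in K^\times$ and a $k$-derivation $\theta$ of $K$ with $\theta x=x$. On Puiseux series in $x$ we also write $\theta$ for $x\,d/dx$.

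\begin{definition}
A branch is a $k(x)$-embedding $K\to\kappa((x^{1/e}))$ commuting with $\theta$, where $\kappa\supset k$ is algebraically closed and $e\geq1$. We denote by $v(g)$ and $\lc(g)$ the leading exponent and the leading coefficient of $g\in K^\times$. The coefficient field $\kappa_0$ is generated by all the coefficients of the elements of $K$. The branch is divisorial if $v$ is a multiple of a divisorial valuation.
\end{definition}

\begin{lemma}\label{branch}
\begin{enumerate}
\item The transcendence degree of $\kappa_0/k$ is at most $n-1$, with equality if and only if the branch is divisorial.
\item A valuation $v$ of $K/k$ with value group $\frac1e\bZ$ and $v(x)=1$ comes from a branch if and only if
\begin{equation}\label{radial}
\theta g/g\equiv v(g)\pmod{\fm_v}\qquad\text{for all }g\in K^\times.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The operator $\theta-\mu$ removes the term in $x^\mu$ from a series. Hence every nonzero coefficient of an element of $K$ is a rational multiple of the leading coefficient of another one. Since $\lc(g)^e$ is the residue of $g^ex^{-ev(g)}$, the field $\kappa_0$ is an algebraic extension of the residue field of $v$. The claim is then Zariski's characterization of divisorial valuations \cite[Lemma 2.45]{KM}.

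(2) The condition is clearly necessary. If it holds, $\theta$ extends to the completion and acts on $\fm_v^j/\fm_v^{j+1}$ by $j/e$. By successive approximation, $\ker\theta$ is a coefficient field of the completion and there is a uniformizer $t$ with $\theta t=t/e$. Then $x/t^e\in\ker\theta$. We pass to the algebraic closure of $\ker\theta$ and rescale $t$ so that $x=t^e$.
\end{proof}

Suppose that $K=k(Z)$ and that $\theta$ generates a foliation $\cF$. Let $E$ be a divisor over $Z$ with $e=\ord_E(x)>0$ and local equation $t$. If $E$ is not invariant, then near its generic point $\theta=tV$ with $V$ regular and $Vt\equiv1/e$, so $v=\frac1e\ord_E$ satisfies \eqref{radial}. Conversely \eqref{radial} implies that $\theta/t$ is regular and transverse to $E$ there. So \textit{the valuations of divisorial branches correspond to the non-invariant divisors over $Z$ along which $x$ vanishes.}

\subsection{The Newton polygon}
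Let $y\in K^\times$. The elements $y,\theta y,\dots,\theta^{n-1}y$ are algebraically dependent over $k(x)$. Choose a nonzero relation $P\in k[x][Y_0,\dots,Y_{n-1}]$ of minimal degree $d$ in $Y$. We abbreviate $P(x,y,\theta y,\dots)$ by $P(y)$ and put $P_s=\partial P/\partial Y_s$. By minimality some $P_s(y)$ is nonzero.

Given a branch, write $y=\sum_{j\geq0}c_jx^{\mu_j}$ with $c_j\neq0$ and $\mu_0<\mu_1<\cdots$. The index $j$ is \textit{characteristic} if
$$\mu_j\notin\Gamma_j:=\bZ+\bZ\mu_0+\dots+\bZ\mu_{j-1}.$$
The next lemma is a uniform version of the Newton polygon argument of Grigoriev and Singer \cite{GS}.

\begin{lemma}\label{newton}
There are at most $dn$ characteristic indices.
\end{lemma}
\begin{proof}
Let $y_j=\sum_{l<j}c_lx^{\mu_l}$. Let $P^{j}$ be obtained from $P$ by substituting $\theta^sy_j+Y_s$ for $Y_s$. Its exponents in $x$ belong to $\Gamma_j$. Give $x$ weight $1$ and each $Y_s$ weight $\mu_j$, and let $I_j\in\kappa[Y]$ be the part of lowest weight of $P^j$, evaluated at $x=1$. It is nonzero, and it vanishes at $p_j=c_j(1,\mu_j,\dots,\mu_j^{n-1})$ because $P(y)=0$. So its degree $h_j$ satisfies $1\leq h_j\leq d$.

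For the same weights, the lowest part of $P^{j+1}$ is $I_j(Y+p_j)$. Since $\mu_{j+1}>\mu_j$, the degree $h_{j+1}$ is at most the smallest degree occurring in $I_j(Y+p_j)$. Thus $h_{j+1}\leq h_j$. If equality holds, $I_j$ and $I_{j+1}$ have the same part $H$ of top degree, and $I_j(Y)=H(Y-p_j)$.

Suppose in addition that $j$ is characteristic. Then $I_j$ has no term of degree $h_j-1$, since comparing weights would give $\mu_j\in\Gamma_j$. Hence $\sum_s\mu_j^s\,\partial H/\partial Y_s=0$, which holds for at most $n-1$ values of $\mu_j$. So an interval of indices on which $h_j$ is constant contains at most $n$ characteristic ones, counting its last index.
\end{proof}

We also need the classical recurrence of Hurwitz \cite{Hu}. Put $\nu=\min_sv(P_s(y))$ and $L(T)=\sum_s a_sT^s$, where $a_s$ is the coefficient of $x^\nu$ in $P_s(y)$. Then $L\neq0$. We call $M$ a \textit{threshold} for $y$ if it is larger than $|\nu|+d|v(y)|$ and than every rational root of $L$.

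From now on we fix finitely many nonzero generators $y$ of $K$ over $k(x)$, with their equations $P$.

\begin{lemma}\label{hurwitz}
Let $M$ be a threshold for all the generators, and $c$ the finite list of their coefficients of exponent at most $M$. Then $\kappa_0=k(c)$. The valuation $v$ is determined by $M$, these exponents, and the ideal of relations of $c$ over $k$.
\end{lemma}
\begin{proof}
Let $\mu>M$ and let $y_{<\mu}$ be the sum of the terms of $y$ of exponent less than $\mu$. Then $P_s(y_{<\mu})-P_s(y)$ has order greater than $\nu$. In particular $\nu$ and $L$ are determined by the terms of exponent at most $M$. In the Taylor expansion of $P(y)$ at $y_{<\mu}$, the terms of degree at least two have order at least $2\mu-d|v(y)|>\mu+\nu$. Therefore
$$L(\mu)\cdot[x^\mu]y=-[x^{\mu+\nu}]P(y_{<\mu}),$$
where brackets denote coefficients. Since $L(\mu)\neq0$, this computes all the remaining coefficients in $k(c)$.
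\end{proof}

\section{Finiteness of dicritical divisors}
\subsection{Limits of divisorial branches}
Consider a sequence of divisorial branches, with fields $\kappa_i$, valuations $v_i$ and leading coefficients $\lc_i$. Fix a non-principal ultrafilter on the indices; in this section ``almost all'' refers to it. Let $\kappa^*$ be the ultraproduct of the $\kappa_i$. Put $\lc(g)=(\lc_i g)_i\in\kappa^*$, and let $F\subset\kappa^*$ be the field generated by $\lc(K^\times)$. The ring
$$\cO=\{g\in K:\ v_i(g)\geq0\text{ for almost all }i\}$$
is a valuation ring whose maximal ideal $\fm$ contains $x$. Taking constant terms gives a homomorphism $g\mapsto\bar g$ from $\cO$ to $F$ with kernel $\fm$. We have $\theta g/g\in\cO$ for $g\in K^\times$, and $\theta\cO\subset\fm$.

The key point is that no new constants appear in the limit.

\begin{proposition}\label{key}
Let $a_i\in k$. If $a=(a_i)_i\in\kappa^*$ is algebraic over $F$, then $a_i$ has the same value for almost all $i$.
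\end{proposition}

We let $\theta$ act on $\Omega=\Omega_{K/k}$ by the Lie derivative. Let $\Lambda\subset\Omega$ be the $\cO$-module generated by the forms $\dlog g$, $g\in K^\times$.

\begin{lemma}\label{functional}
For every $k$-derivation $\delta$ of $\kappa^*$ there is an $\cO$-linear map $\varphi:\Lambda\to\kappa^*$ such that
\begin{equation}\label{phi}
\varphi(\dlog g)=\delta(\lc g)/\lc g\qquad(g\in K^\times).
\end{equation}
Moreover $\theta\Lambda\subset\Lambda$ and $\varphi\circ\theta^2=0$.
\end{lemma}
\begin{proof}
We must check that \eqref{phi} respects any $\cO$-linear relation between finitely many forms $\dlog g_j$. By Hironaka's theorem there is a smooth projective model of $K$ such that, at the center $p$ of $\cO$, each $g_j$ is a unit times a Laurent monomial in a regular system of parameters $z_1,\dots,z_r$ of $\cO_p$. Let $w_1,\dots,w_{n-r}\in\cO_p$ lift a transcendence basis of $k(p)$. The forms $\dlog z_l$ and $\dlog w_l$ are a basis of $\Omega$, and their $\cO$-span contains the $\dlog g_j$. Define $\varphi$ on this basis by \eqref{phi}. Then $u\mapsto\varphi(du)$ and $u\mapsto\delta\bar u$ are two derivations $\cO_p\to\kappa^*$ which agree on the $z_l$ and the $w_l$, so they are equal. Hence \eqref{phi} holds for the units of $\cO_p$, and therefore for the $g_j$.

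For $w\in\cO\setminus\{0\}$ we have $dw=w\dlog w\in w\Lambda$. With $w=\theta g/g$ this gives $\theta\dlog g=dw\in\Lambda$ and $\theta^2\dlog g=d(\theta w)\in\fm\Lambda$. Since $\theta\cO\subset\fm$, we obtain $\theta\Lambda\subset\Lambda$ and $\theta^2\Lambda\subset\fm\Lambda$.
\end{proof}

The next lemma is an elementary case of the saturation theorem of G\'erard and Levelt \cite{GL}. We write $t=x^{1/e}$.

\begin{lemma}\label{lattice}
Let $S\subset\kappa((t))^n$ be finite, and let $R$ be the $\kappa[[t]]$-module generated by $S,\theta S,\dots,\theta^{n-1}S$. Then $R$ is stable by $\theta$. If $\psi$ is a linear form on $R/tR$ with $\psi\circ\theta^2=0$, there is a linear form $\sigma$ on $\kappa((t))^n$ with constant coefficients which maps $R$ into $\kappa[[t]]$ and reduces to $\psi$.
\end{lemma}
\begin{proof}
Let $s\in S$. In a suitable basis $(\epsilon_j)$ of $\kappa^n$, the nonzero components of $s$ have distinct orders $a_j$ in $t$. By Vandermonde's determinant, $s,\dots,\theta^{n-1}s$ generate the same module as the corresponding vectors $t^{a_j}\epsilon_j$. Hence
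$$R=\Big\{\sum_a t^ac_a:\ c_a\in V_a\Big\}$$
for an increasing family of subspaces $V_a\subset\kappa^n$. So $R$ is stable, and $\theta$ acts on the summand $V_a/V_{a-1}$ of $R/tR$ by $a/e$. It follows that $\psi$ vanishes on all the summands except $V_0/V_{-1}$. Any extension to $\kappa^n$ of the resulting linear form on $V_0$ is a suitable $\sigma$.
\end{proof}

\begin{proof}[Proof of proposition \ref{key}]
Suppose that $a\notin k$. Then $a$ is transcendental over $k$, so there is a $k$-derivation $\delta$ of $\kappa^*$ with $\delta a\neq0$. Choose a finite set $G\subset K^\times$ which contains $x$ and generates $K$, such that $a$ is algebraic over $k(\lc G)$. Let $R\subset\Lambda$ be generated by the $\theta^j\dlog g$ with $g\in G$ and $0\leq j<n$. It is a free $\cO$-module of rank $n$.

Consider the $i$-th branch. Since it is divisorial, its residue field has a transcendence basis with $n-1$ elements. Choose $k$-derivations $D_1,\dots,D_{n-1}$ of $\kappa_i$ dual to this basis, and let them act on the coefficients of series. The derivations $D_1,\dots,D_{n-1},\theta$ from $K$ to $\kappa_i((t))$ commute with $\theta$. They are linearly independent, as one sees by evaluating them on $x$ and on lifts of the transcendence basis. So they identify $\Omega\otimes_K\kappa_i((t))$ with $\kappa_i((t))^n$, compatibly with $\theta$.

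Let $R_i$ be the $\kappa_i[[t]]$-module with the same generators as $R$. For almost all $i$, a fixed basis of $R$ is a basis of $R_i$. By lemma \ref{lattice} the $R_i$ are stable by $\theta$, hence so is $R$. The map $\varphi$ of lemma \ref{functional} is therefore represented on $R$ by linear forms $\psi_i$ on $R_i/tR_i$, with $\psi_i\circ\theta^2=0$ for almost all $i$.

By lemma \ref{lattice} again, $\psi_i$ is the reduction of $\delta_i+s_i\theta$, where $\delta_i$ is a $k$-derivation of $\kappa_i$ and $s_i\in\kappa_i$. This means that
$$\psi_i(\dlog g)=\frac{\delta_i(\lc_i g)}{\lc_i g}+s_iv_i(g)\qquad(g\in G).$$
Taking $g=x$ gives $s_i=0$ for almost all $i$. So the derivation $\delta^*=(\delta_i)_i$ of $\kappa^*$ agrees with $\delta$ on $\lc G$, and hence on $a$. But $\delta^*a=0$ because $a_i\in k$. This is a contradiction.
\end{proof}

\subsection{Proof of the finiteness theorem}
\begin{theorem}\label{finbranch}
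Only finitely many valuations come from divisorial branches.
\end{theorem}
\begin{proof}
Otherwise take a sequence as above with pairwise distinct $v_i$. For $g\in K^\times$, the sequence $(v_i(g))_i$ is the residue of $\theta g/g$, so it belongs to $F$. By proposition \ref{key} it is almost everywhere equal to a fixed rational number. As in lemma \ref{branch}, $F$ is then algebraic over $\cO/\fm$, so its transcendence degree is at most $n-1$.

Let $y$ be one of the generators. Its first exponent has a fixed value $\mu_0$ for almost all $i$. Its next exponents are the valuations of $(\theta-\mu_0)y$, of $(\theta-\mu_1)(\theta-\mu_0)y$, and so on, as long as these elements are nonzero. So each of them has a fixed value $\mu_j$ for almost all $i$, and the corresponding coefficient defines an element of $F$. By lemma \ref{newton}, the sequence $(\mu_j)$ has at most $dn$ characteristic indices. Its denominators are therefore bounded, and it is finite or tends to infinity.

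The numbers $v_i(y)$ and $\nu$ are also fixed for almost all $i$, and the polynomials $L_i$ define a nonzero polynomial over $F$. By proposition \ref{key}, the set of rational roots of $L_i$ is the same for almost all $i$. So a single $M$ is a threshold for all the generators and almost all $i$. The exponents at most $M$ are finite in number and are the same for almost all $i$.

Let $c_i$ be the list of the corresponding coefficients and $c=(c_i)_i$. The ideal of $c$ over $k$ is a prime ideal of dimension at most $n-1$. Being finitely generated, it is contained in the ideal of $c_i$ for almost all $i$. The latter has dimension $n-1$ by lemmas \ref{branch} and \ref{hurwitz}, so the two ideals are equal. By lemma \ref{hurwitz} almost all the $v_i$ coincide, which is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{finite}]
The local leaves through general points of a dicritical divisor fill an open set, and in $Z$ they pass through its center. In a flow box, the plaques meeting a subset of codimension two do not fill an open set. So the center is contained in $\Sing\cF$.

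Cover $Z$ by finitely many affine open sets, and choose on each a nonzero regular function $x$ vanishing on $\Sing\cF$. Every dicritical divisor $E$ satisfies $\ord_E(x)>0$ for one of these functions. This $x$ is not a first integral, since $E$ is not invariant. Hence $\cF$ has a unique rational generator $\theta$ with $\theta x=x$, and theorem \ref{finbranch} leaves finitely many possibilities for $E$.

On a smooth projective model dominating $Z$ on which all these divisors appear, there is no dicritical divisor. The same is true on every higher smooth model.
\end{proof}

\section{Entire leaves and subvarieties of codimension two}
\subsection{Non-divisorial branches}
We keep the notation of section 2. The following proposition combines the classical estimate for the denominators of a formal solution (see \cite{Mah}) with a dimension count. Playing high vanishing along a formal separatrix against the First Main Theorem is in the spirit of \cite{McQ}.

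\begin{proposition}\label{siegel}
Let $v$ come from a non-divisorial branch. For every $A>0$ there are $m\geq1$ and a polynomial $Q$ over $k$, of degree at most $m$ in $x$ and the generators $y$, such that $Q\neq0$ in $K$ and $v(Q)\geq Am$.
\end{proposition}
\begin{proof}
Put $t=x^{1/e}$ and choose an integer $h$ such that $h/e$ is a threshold for all the generators. Write each of them as $y=y^0+t^hw$, where $y^0$ is the sum of the terms of order at most $h$ in $t$ and $w=\sum_{j\geq1}w_jt^j$. Let $B$ be the $k$-algebra generated by the coefficients of the $y^0$, filtered by the degree in these coefficients. By lemma \ref{branch} we have $\dim B\leq n-2$. Below, $C$ denotes constants depending only on the branch and on these choices.

Expand $P(y)=0$ at $y^0$ and divide by $t^{h+e\nu}$. The estimates in the proof of lemma \ref{hurwitz} give
$$L(\theta+h/e)\,w=t\,W(t,w,\theta w,\dots,\theta^{n-1}w),$$
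where $W$ is a polynomial over $B$. Let $b_j\in B$ be the product over the generators of the numbers $L((h+j)/e)$. It is nonzero and of bounded degree.

We claim that $w_j$ is a $k$-linear combination of terms $b\prod_{l\leq j}b_l^{-s_l}$, with $b\in B$ of degree at most $Cj$ and $s_l\leq j/l$. Indeed $b_jw_j$ is a combination of products $w_{j_1}\cdots w_{j_r}$ with $j_1+\dots+j_r<j$, whose coefficients have bounded degree. The claim follows by induction.

Now let $Q$ have degree at most $m$, and let $N\geq m\geq2$. For a fixed integer $C_0$, the series $t^{C_0m}Q$ is a polynomial in $t$ and the $w$ with coefficients of degree at most $m$ in $B$. Multiply its first $N$ coefficients by $\prod_{l\leq N}b_l^{\lfloor N/l\rfloor}$. We obtain elements of $B$ of degree at most $CN\log N$. So their vanishing imposes at most
$$CN(N\log N)^{n-2}$$
linear conditions over $k$ on $Q$. For $N=\lceil(eA+C_0+1)m\rceil$ this number is $o(m^n)$. The polynomials of degree at most $m$ span a subspace of $K$ of dimension at least $m^n/n!$, which concludes the proof.
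\end{proof}

\subsection{Proof of theorem \ref{codim}}
Let $k\subset\bC$ be a countable algebraically closed field of definition of $Z$, $\cF$ and $Y$. Since $f$ is Zariski dense, it embeds $K=k(Z)$ in the field of meromorphic functions. It suffices to count the set $\Sigma=f^{-1}(Y\cap U)$, where $U$ is an affine open set defined over $k$ which meets $Y$. Choose a nonzero $x\in k[U]$ vanishing on $Y\cap U$. It is not constant along $f$, so $\cF$ has a generator $\theta$ with $\theta x=x$. Along $f$ we have $\theta g=xg'/x'$. Hence for $z\in\Sigma$ and $g\in K^\times$,
\begin{equation}\label{radz}
(\theta g/g)(z)=\ord_z(g)/\ord_z(x).
\end{equation}

Suppose that $N^1(r_i,\Sigma)\geq\varepsilon T_f(r_i)$ for some $\varepsilon>0$ and $r_i\to\infty$. View each $\ord_z$ as a point of the compact metrizable space $(\bZ\cup\{\pm\infty\})^{K^\times}$. After extraction, the probability measures
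$$\frac1{N^1(r_i,\Sigma)}\sum_{z\in\Sigma}\log^+\frac{r_i}{\max(1,|z|)}\ \delta_{\ord_z}$$
converge to a probability measure $\rho$. By the First Main Theorem, for $g\in K^\times$,
\begin{equation}\label{fmt}
\int\max(v(g),0)\,d\rho(v)\leq\limsup_{i\to\infty}\frac{T(r_i,g)}{\varepsilon T_f(r_i)}<\infty.
\end{equation}

Applying this to all $g$ and $1/g$, we see that $\rho$-almost every $v$ takes finite values. Such a $v$ is a valuation of $K/k$ with center in $Y$. By \eqref{radz}, the valuation $v/v(x)$ satisfies \eqref{radial}, so it comes from a branch. This branch is not divisorial: otherwise it would give a non-invariant divisor with center in $Y$, which would be either dicritical or a component of $Y$.

Since $k$ is countable, lemma \ref{hurwitz} shows that there are only countably many such valuations. So one of them, say $v$, is an atom of $\rho$. For the polynomial $Q$ of proposition \ref{siegel} we have $T(r,Q)\leq CmT_f(r)+O(1)$, with $C$ independent of $A$ and $m$. Then \eqref{fmt} gives $\rho(\{v\})\,A\leq C/\varepsilon$. As $A$ is arbitrary, this is a contradiction. \qed

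\subsection{Applications}
\begin{corollary}\label{transv}
Under the hypotheses of theorem \ref{codim}, let $E\subsetneq Z$ be any algebraic subset. Apart from a set whose reduced counting function is $o(T_f(r))$, the points of $f^{-1}(E)$ are mapped to points where $E$ is a smooth hypersurface and $\cF$ is regular and transverse to $E$.
\end{corollary}
\begin{proof}
The other points of $E$ form an algebraic subset whose components of codimension one are invariant.
\end{proof}

A meromorphic function $g$ is \textit{differentially algebraic} if the field $\bC\langle g\rangle$ generated by $g$ and its derivatives has finite transcendence degree. This field is then finitely generated.

\begin{corollary}
Let $g,h$ be non-constant differentially algebraic meromorphic functions on $\bC$ such that $\bC\langle g\rangle$ and $\bC\langle h\rangle$ are algebraically independent over $\bC$. Then the reduced counting function of their common zeros is $o(T(r,g)+T(r,h))$, outside a set of radii of finite measure.
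\end{corollary}
\begin{proof}
The derivation $\partial=d/dz$ defines a foliation on the models of $\bC\langle g,h\rangle$. Choose a smooth projective model $Z$ without dicritical divisors on which $g$ and $h$ are morphisms to $\bP^1$. The functions define a Zariski dense leaf $f$ with $f'=\partial\circ f$. By the logarithmic derivative lemma, $T_f(r)=O(T(r,g)+T(r,h))$ outside a set of finite measure.

Let $E$ be a non-invariant divisor contained in $\{g=h=0\}$. Suppose that $\partial$ has neither a zero nor a pole along $E$. Taylor expansion with respect to $\partial$ embeds $\bC(Z)$ in $\bC(E)((t))$. The coefficients of an element of $\bC\langle g\rangle$ are residues of elements of $\bC\langle g\rangle$, and likewise for $h$. So $\bC(E)$ is generated by the residue fields of these two subfields. The valuation is non-trivial on both, hence $\dim E\leq\dim Z-2$, which is absurd.

So $\partial$ has a zero or a pole along $E$. The equation $f'=\partial\circ f$ then allows $f$ to meet $E$ only in a proper algebraic subset of $E$. We conclude by theorem \ref{codim}.
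\end{proof}

\section{A Second Main Theorem for stationary leaves}
\subsection{Stationary functions}
Let $\mu$ be a stationary curve. A \textit{stationary function} is a measurable map $f\mapsto g_f$ to the meromorphic functions on $\bC$ which commutes with translations. Stationary divisors and measures on $\bC$ are defined in the same way. All statements about these objects hold almost surely.

We use the spatial ergodic theorem \cite{NZ} in the following form. For a stationary positive measure $\tau$, the ratio $\tau(\{|z|<r\})/\pi r^2$ tends to the expected mass of the unit square, denoted by $\dens(\tau)\in[0,\infty]$. If $\dens(\tau)=0$ then $\tau=0$. If $\dens(\tau)$ is finite, the images of $R^{-2}\tau$ by $z\mapsto z/R$ converge weakly to $\dens(\tau)$ times Lebesgue measure. Applied to the sets $\{|g|>A\}$, this shows that for a stationary function $g$, the functions $g(Rz)$ are locally bounded in measure as $R\to\infty$.

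By ergodicity, the stationary functions with $T(r,g)=O(r^2)$ form a field $\bF$. It is stable by differentiation. The zeros and the poles of a nonzero element have finite density.

The following residue theorem is proved by rescaling, in the manner of Eremenko and Sodin \cite{ES}. For stationary functions with prescribed poles, compare \cite{SWY}.

\begin{lemma}\label{residue}
Let $\lambda\in\bF$ have only simple poles $a$, with integer residues $n_a$ such that $\sum|n_a|\delta_a$ has finite density. Then $\dens(\sum n_a\delta_a)=0$.
\end{lemma}
\begin{proof}
The series $S(z)=\sum2n_a(z-a)^{-3}$ converges and defines a stationary function. The expectation of $\log^+|S(0)|$ is finite: the terms with $|a|\geq1$ have an integrable sum, and the others are controlled by $\sum_{|a|<1}(2|n_a|+3\log(1/|a|))$. So the averages of $\log^+|S|$ on large discs are bounded. Hence $m(r',S)=O(1)$ for some $r'$ in each interval $[r,2r]$, and $T(r,S)=O(r^2)$.

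Therefore $G=\lambda''-S$ is an entire function in $\bF$. Put $u=\log(1+|G|^2)$. The functions $R^{-2}u(Rz)$ are non-negative and subharmonic with bounded circular means, so they are locally uniformly bounded. They tend to $0$ in measure, hence in $L^1_{loc}$. Thus the Laplacian of $u$ has density zero, and $G$ is constant.

On the unit disc write
$$\frac{\lambda(Rz)}R=\frac1{R^2}\sum_{|a|<R}\frac{n_a}{z-a/R}+H_R(z),$$
with $H_R$ holomorphic. Let $c=\dens(\sum n_a\delta_a)$. The left hand side tends to $0$ in measure. The first term on the right tends in $L^1$ to the Cauchy transform of $c$ times Lebesgue measure on the disc, which is $c\pi\bar z$. So $H_R\to-c\pi\bar z$ in measure. On the other hand
$$H_R''(z)=RG+\frac1{R^2}\sum_{|a|\geq R}\frac{2n_a}{(z-a/R)^3},$$
and the last term is bounded on $|z|<1/2$. On this disc $H_R$ is therefore the sum of a polynomial of degree at most two and a uniformly bounded holomorphic function. Convergence in measure forces the polynomials to be bounded too. By Montel's theorem $c\pi\bar z$ is holomorphic, so $c=0$.
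\end{proof}

\begin{corollary}\label{product}
For $g\in\bF^\times$, the divisor of $g$ has density zero and $m(r,g)=o(r^2)$.
\end{corollary}
\begin{proof}
Apply lemma \ref{residue} to $g'/g$. If $g$ is not constant, the same argument for $g-b$ shows that the $b$-points have the same density as the poles, for every $b\in\bC$. Integrating in $b$, we find that this is also the density of $g^*\omega_{FS}$. The First Main Theorem gives the second assertion.
\end{proof}

\subsection{Degrees of subbundles}
We now assume the hypotheses of theorem \ref{smt}. We have $T_f(r)=O(r^2)$, so $\bC(Z)\subset\bF$. By theorem \ref{finite} we may replace $Z$ by a model without dicritical divisors on which $\pi$ is a morphism. The lifted curves still satisfy $T_f(r)=O(r^2)$.

For $Y$ as in theorem \ref{codim}, the stationary set $f^{-1}(Y)$ has density zero, so \textit{it is empty}. In particular $f$ avoids $\Sing\cF$. We get an exact sequence of vector bundles on $\bC$
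$$0\to f^*N^*_\cF\to f^*\Omega_Z\to f^*K_\cF\to0,$$
and the Bott connection induces a holomorphic connection $\nabla$ on $f^*N^*_\cF$.

Put $V=\Omega_{\bC(Z)/\bC}\otimes_{\bC(Z)}\bF$, and let $V_0\subset V$ be the hyperplane defined by $N_\cF^*$. The connection is given by a rational formula, so it acts on $V_0$. An $\bF$-subspace $U\subset V$ defines a subbundle of $f^*\Omega_Z$. A generator $\eta$ of $\det U$ is a meromorphic section of the determinant of this subbundle, and we put
$$\deg U=\dens(\operatorname{div}\eta).$$
Using finitely many algebraic frames of $\Omega_Z$, one bounds $|\ord_z\eta|$ by $\sum_j|\ord_zg_j|$ for finitely many $g_j\in\bF^\times$. So the density exists, and by corollary \ref{product} it does not depend on $\eta$.

Degrees of quotients are defined in the same way. They are additive in exact sequences. If there is a holomorphic, generically bijective $\bF$-linear map between two such bundles, the degree of the source is at most that of the target.

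Let $\varrho$ be the density of the zeros of $f'$, counted with multiplicity.

\begin{proposition}\label{degree}
Every subspace $U\subset V$ has $\deg U\leq0$. If $U\not\subset V_0$, then $\deg U\leq-\varrho$.
\end{proposition}
\begin{proof}
First let $U\subset V_0$ be stable by $\nabla$. Write $\nabla\eta=\lambda\eta$ with $\lambda\in\bF$. The connection is holomorphic on the subbundle defined by $U$, so $\lambda$ has simple poles with residues $\ord_z\eta$. By lemma \ref{residue}, $\deg U=0$.

Next suppose that some subspace of $V_0$ has positive degree, and take such a subspace $U_0$ of minimal dimension. All its nonzero quotients have positive degree. Put $U_{l+1}=U_l+\nabla U_l$. The connection induces a linear map $U_l\to U_{l+1}/U_l$ which is holomorphic and generically surjective. By induction, all the nonzero quotients of every $U_l$ have positive degree. But $U_l$ is stable by $\nabla$ for large $l$, which contradicts the first case.

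Finally let $U\not\subset V_0$. Contraction with $f'$ is a nonzero holomorphic map from the line bundle $U/(U\cap V_0)$ to the trivial bundle. It vanishes at each $z$ to order at least $\ord_zf'$. So this line bundle has degree at most $-\varrho$, while $\deg(U\cap V_0)\leq0$.
\end{proof}

\subsection{Proof of theorem \ref{smt}}
The curve $g=\pi\circ f$ is stationary and non-constant, so $T_g(r)\sim cr^2$ with $c>0$. By corollary \ref{product}, its proximity function to a very ample divisor is $o(r^2)$. Writing any divisor $H$ on $X$ as a difference of effective very ample divisors, we obtain
\begin{equation}\label{TN}
T_g(r,H)=\frac{\pi r^2}2\dens(g^*H)+o(r^2).
\end{equation}

Let $\omega$ be a nonzero rational form of top degree on $X$, and $H$ its divisor as a section of $K_X+D$. The form $\eta=\pi^*\omega$ generates $\det U$, where $U\subset V$ is spanned by the pull-backs of the rational $1$-forms on $X$. Since $g$ is not constant, $U\not\subset V_0$.

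Let $E=\pi^{-1}(D)$ with its reduced structure. The exceptional set of corollary \ref{transv} is stationary of density zero, hence empty. So if $f(z)\in E$, then $E$ is smooth and transverse to $\cF$ at $f(z)$, and
$$\ord_z(f^*E)=1+\ord_zf'.$$
The pull-back of a local generator of $K_X+D$ has at most a simple pole along $E$. Therefore, for every $z\in\bC$,
$$\ord_z(g^*H)\leq\ord_z\eta+\ord_zf'+\mathbf 1_{g^{-1}(D)}(z).$$
Taking densities and using proposition \ref{degree}, we obtain
$$\dens(g^*H)\leq\deg U+\varrho+\dens(g^{-1}(D))\leq\dens(g^{-1}(D)),$$
where $g^{-1}(D)$ is counted without multiplicity. With \eqref{TN} this gives
$$T_g(r,K_X+D)\leq N^1_g(r,D)+o(T_g(r)).$$

Suppose now that $X$ is not special. By \cite{C04}, a fibration of general type defines an invertible subsheaf $\cO_X(H)\subset\Omega_X^p$ of Kodaira dimension $p\geq1$, generically generated by the pull-back of a form of top degree on the base. Proposition \ref{degree}, applied to the subspace spanned by the $1$-forms of the base, gives $\dens(g^*H)\leq0$. Two independent sections of a multiple of $H$ then have a ratio $\phi$ with $T(r,\phi\circ g)=o(r^2)$. So the stationary function $\phi\circ g$ is constant, which contradicts Zariski density. \qed

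\begin{example}
The inequality is sharp. Let $\wp_1,\dots,\wp_n$ be the Weierstrass functions of pairwise non-isogenous elliptic curves. The diagonal flow on their product has Zariski dense orbits, which project to the curves $g(z)=(\wp_j(z+a_j))_j$ in $X=(\bP^1)^n$. Let $D$ be the union of the fibers over the four branch values of each $\wp_j$. Then $T_g(r,K_X+D)$ and $N^1_g(r,D)$ are both asymptotic to $2\sum_jT(r,\wp_j)$.
\end{example}

\section{Applications to orbifolds}
An entire curve in $X\subset\bP^N$ is \textit{differentially algebraic} if its affine coordinates are. The order of the equations is arbitrary.

\begin{theorem}\label{orb}
Let $\mu$ be a stationary curve in a projective manifold $X$ of positive dimension, almost surely Zariski dense and differentially algebraic. Then $X$ is special and, for every $D$, conjecture \ref{conj} holds for almost every curve. If almost every curve is an orbifold curve of $(X/\Delta)$, then $\kappa(K_X+\Delta)\leq0$. In particular $(X/\Delta)$ is not of general type.
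\end{theorem}
\begin{proof}
The differential equations of bounded order and degree satisfied by a curve $g$ form a vector space, which depends measurably on $g$ and is invariant by translation. By ergodicity it is almost surely constant. So the differential field generated by the coordinates is almost surely the function field of one projective manifold $Z$. It comes with a rational vector field and a dominant rational map to $X$. The curves lift to Zariski dense leaves $f$ in $Z$. By the logarithmic derivative lemma $T_f(r)=O(r^2)$, so the lifted measure has finite mean area, and theorem \ref{smt} applies.

For an orbifold curve we have $N^1_g(r,D_i)\leq\frac1{m_i}T_g(r,D_i)+O(1)$. As in \cite{Rou}, the inequality for $D=\sum D_i$ then gives
$$T_g(r,K_X+\Delta)\leq o(r^2).$$
By the argument at the end of the proof of theorem \ref{smt}, no multiple of $K_X+\Delta$ has two independent sections.
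\end{proof}

Recall that a Brody curve is an entire curve with bounded derivative. Its order function is $O(r^2)$.

\begin{corollary}
Let $(X/\Delta)$ be a smooth projective orbifold of general type, and $g$ a differentially algebraic orbifold Brody curve with $\limsup T_g(r)/r^2>0$. Then some non-constant limit of translates of $g$ is algebraically degenerate.
\end{corollary}
\begin{proof}
The translates of $g$ have compact closure. Average them over discs of radii $r_i\to\infty$ on which the area of $g$ is at least $cr_i^2$, with $c>0$. A limit is an invariant probability measure with positive mean area, and so is one of its ergodic components $\mu$. Almost every curve for $\mu$ is non-constant.

Suppose that all the non-constant curves in the closure are Zariski dense. They satisfy the differential equations of $g$, and by Hurwitz's theorem on zeros they are orbifold curves. Then $\mu$ contradicts theorem \ref{orb}.
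\end{proof}

\begin{remark}
For an arbitrary Zariski dense leaf, theorem \ref{codim} shows that the poles of the Bott connection are rare. To reach conjecture \ref{conj} for all leaves by this method, one would still have to control the residues at these poles and the integral of the connection form along the boundary circle. For stationary leaves there are no such poles, and lemma \ref{residue} replaces the boundary estimate.
\end{remark}

\end{document}
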